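\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\frF}{\mathfrak F}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\title[Universal blowup for the Hou--Luo model]{Universal finite-time blowup and gradient growth\\ for the periodic Hou--Luo model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hou--Luo model for the boundary dynamics of the axisymmetric Euler equations on the circle. We prove that every smooth solution with nonconstant transported scalar $\theta$ blows up in finite time, both forward and backward. No symmetry, sign, size, or nondegeneracy condition is imposed. The total lifespan is at most $17m^{-1/2}$, where $m$ is the mean of $|\theta_x|$, whatever the initial vorticity. Universal blowup also holds for the velocity law of any monotone boundary layer. For constant $\theta$ the solution is global, and the vorticity gradient grows at least like $e^{ct^2}$ unless the vorticity is constant. The proofs identify the positive force in the Lagrangian strain equation with a Littlewood--Paley square function and combine it with an entropy inequality.
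\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec:intro}

We consider the Hou--Luo model (HL for short)
\begin{equation}\label{eq:HL}
\omega_t+u\omega_x=\theta_x,\qquad \theta_t+u\theta_x=0,\qquad u_x=H\omega,
\end{equation}
on $\T=\mathbb R/2\pi\mathbb Z$. Here $\omega$ is the vorticity, $\theta$ is a transported scalar, and
\[
Hg(x)=\frac1{2\pi}\,\mathrm{p.v.}\!\int_{-\pi}^{\pi}g(z)\cot\frac{x-z}2\dd z,
\qquad \widehat{Hg}(k)=-\mathrm i\sgn(k)\,\hat g(k).
\]
We write $\av g$ for the mean of $g$ over $\T$ and put $\|g\|_2^2=\av{g^2}$. The velocity is normalized by $\av u=0$. Any other normalization only translates the solution.

Luo and Hou proposed \eqref{eq:HL} together with their numerical evidence for a boundary singularity of the three-dimensional axisymmetric Euler equations \cite{LH1,LH2}. Away from the axis, those equations are modeled by the Boussinesq system
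\begin{equation}\label{eq:Bous}
\omega_t+\boldsymbol u\cdot\nabla\omega=\theta_x,\qquad
\theta_t+\boldsymbol u\cdot\nabla\theta=0,\qquad
\boldsymbol u=\nabla^\perp(-\Delta)^{-1}\omega,\qquad y>0,
\end{equation}
with $\theta$ in the role of the squared swirl. On the wall $y=0$, the first two equations of \eqref{eq:HL} hold exactly. The third is the wall velocity induced by a vorticity that does not depend on $y$.

Singularities of the HL model have been constructed by several methods. After the work of Choi, Kiselev, and Yao on a simplified velocity law \cite{CKY}, Choi, Hou, Kiselev, Luo, \v Sver\'ak, and Yao proved blowup for \eqref{eq:HL} from smooth data \cite{CHKLSY}. Do, Kiselev, and Xu extended that result to the law of a boundary layer of finite thickness and to other perturbed kernels \cite{DKX}. On the line, Chen, Hou, and Huang gave a computer-assisted proof of asymptotically self-similar blowup \cite{CHH}, and Huang, Qin, Wang, and Wei constructed exact self-similar profiles analytically \cite{HQWW}. For the Boussinesq and Euler equations with boundary, blowup from smooth data is due to Chen and Hou \cite{CH}.

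All of these HL results take $\omega$ odd and $\theta$ even. They also require either sign conditions on a half-period or half-line, or closeness to a particular profile. The symmetry fixes a hyperbolic stagnation point, and the signs keep the flow compressive there. It is natural to ask whether the singularity survives when the symmetry is broken, and whether it is exceptional or typical. To our knowledge, both questions have remained open. Results without symmetry are available for some scalar equations. Silvestre and Vicol obtained one for the C\'ordoba--C\'ordoba--Fontelos equation \cite{CCF,SV}, and Preston and Washabaugh proved that all nontrivial smooth solutions of the periodic Wunsch equation break down \cite{PW}.

Our first result answers both questions for the periodic model. A solution can avoid blowup only if $\theta$ is constant. For smooth data, let $(T_-,T_+)\ni0$ denote the maximal interval of smooth existence, and put
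\begin{equation}\label{eq:m}
m=\av{|\theta_{0x}|}.
\end{equation}

\begin{theorem}[Universal blowup]\label{thm:main}
Let $\omega_0,\theta_0\in C^\infty(\T)$, with $\theta_0$ nonconstant. The solution of \eqref{eq:HL} has the following properties.
\begin{enumerate}
\item[(i)] \emph{Lifespan.} Both $T_-$ and $T_+$ are finite, and
\[
T_+-T_-\le 17\,m^{-1/2}.
\]
\item[(ii)] \emph{Vorticity blowup.} We have
\[
\lim_{t\uparrow T_+}\|\omega(t)\|_\infty=\infty,\qquad
\int_0^{T_+}\|\omega(t)\|_\infty\dd t=\infty,
\]
and likewise at $T_-$.
\item[(iii)] \emph{Upper bound on the growth.} There is a constant $C_0$, depending on the data, such that
\[
\int_0^t\|\theta_x(s)\|_2^2\dd s\le
\frac{C_0}{T_+-t}\log\Bigl(2+\frac1{T_+-t}\Bigr)\qquad(0\le t<T_+).
\]
\end{enumerate}
\end{theorem}

The bound in (i) does not involve $\omega_0$. Its exponent is optimal, because the scaling $(\omega,\theta)\mapsto(\lambda\omega(x,\lambda t),\lambda^2\theta(x,\lambda t))$ multiplies $m$ by $\lambda^2$ and divides the lifespan by $\lambda$.

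The conclusion does not depend on the assumption that the vorticity is independent of $y$. A vorticity of the form $\omega(x)\phi(y)$ in \eqref{eq:Bous} induces the following wall velocity.

\begin{definition}[Monotone layer laws]\label{def:layer}
Let $\phi:(0,\infty)\to[0,1]$ be nonincreasing and not identically zero. The \emph{layer law} with profile $\phi$ is
\begin{equation}\label{eq:layer}
\hat u(0)=0,\qquad \hat u(k)=-s_{|k|}\,\hat\omega(k)\quad(k\ne0),\qquad
s_k=\int_0^\infty e^{-ky}\phi(y)\dd y .
\end{equation}
\end{definition}

The choice $\phi\equiv1$ gives $u_x=H\omega$. The choice $\phi=\mathbf 1_{(0,a)}$ gives the layer of thickness $a$ considered in \cite{DKX}.

\begin{theorem}[Blowup for every monotone layer]\label{thm:layer}
Replace the relation $u_x=H\omega$ in \eqref{eq:HL} by any layer law. Then Theorem~\ref{thm:main} remains true, with the bound in {\rm(i)} replaced by $17\,(s_1m/2)^{-1/2}$.
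\end{theorem}

For constant $\theta_0$, equation \eqref{eq:HL} reduces to a transport equation that is known to be globally well posed \cite{OSW}. Our last result shows that all of its nonconstant solutions create small scales faster than exponentially.

\begin{theorem}[Universal gradient growth]\label{thm:growth}
Let $\theta_0$ be constant and let $\omega_0\in C^\infty(\T)$ be nonconstant. The solution of \eqref{eq:HL} is global, and there is $c_0>0$ such that
\[
\|\omega_x(t)\|_2\ge e^{c_0t^2}\qquad\text{for all sufficiently large }|t|.
\]
\end{theorem}

These theorems do not locate the singularity or describe its profile. They also do not cover the real line or the two-dimensional system \eqref{eq:Bous}.

The argument starts from an idea of Hou, Qin, and Song \cite{HQS}. For the generalized Constantin--Lax--Majda equation, they show that a nonnegative quadratic force in the material equation for $u_x$ makes a power of the flow Jacobian convex in time, and they deduce global regularity. The sign of this force was discovered by Bauer, Kolev, and Preston \cite{BKP}, whose inequality also covers power-type multipliers, and it was used for blowup in \cite{BKP,PW}. In the HL model the same force competes with a term $H\theta_x$ of no definite sign. We therefore average the strain equation against the transported measure $|\theta_x|\dd x$, and we need a lower bound for the force beyond its sign.

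The lower bound comes from recognizing the force as the square of the classical Littlewood--Paley function $g^*$ of the vorticity \cite{Zygmund}. Our entropy inequality for it is a dual form of the subgaussian estimates of Chang, Wilson, and Wolff \cite{CWW}. Its proof is the analytic counterpart of Meyer's martingale description of $g^*$ \cite{Meyer} and F\"ollmer's entropy formula \cite{Follmer}. Second time derivatives of functionals of $\theta$, including entropies, were used in \cite{CHKLSY} within the symmetric class. The logarithmic step in the continuation argument follows \cite{BKM}. The new ingredients are the use of this square function in the dynamics and the monotone functional \eqref{eq:Z}.

Section~\ref{sec:flow} introduces the flow and proves a continuation criterion in terms of the vorticity alone. Section~\ref{sec:force} establishes the square representation of the force and the entropy inequality. Section~\ref{sec:blowup} derives a Riccati inequality and proves the three theorems. Appendix~\ref{app:local} contains the standard Sobolev estimates.

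\section{Continuation and the flow}\label{sec:flow}

This section collects the Lagrangian identities used below and shows that a finite lifespan forces the vorticity to blow up. Throughout it, $u$ is given by an arbitrary layer law. The system is invariant under $(t,\omega,u)\mapsto(-t,-\omega,-u)$, so statements about $T_-$ follow from those about $T_+$.

Define the material derivative, the flow, and its Jacobian by
\[
D=\partial_t+u\partial_x,\qquad \eta_t(t,\alpha)=u(\eta(t,\alpha),t),\quad \eta(0,\alpha)=\alpha,\qquad J=\eta_\alpha>0 .
\]
We call a continuous function $\varrho$ a \emph{transported density} if
\[
\varrho(\eta(t,\alpha),t)\,J(t,\alpha)=\varrho(\alpha,0).
\]
The change of variables $x=\eta(t,\alpha)$ then gives, for every smooth $g$,
\begin{equation}\label{eq:transport}
\frac{\mathrm d}{\mathrm dt}\av{\varrho\,g}=\av{\varrho\,Dg}.
\end{equation}
Differentiating $\theta(\eta(t,\alpha),t)=\theta_0(\alpha)$ in $\alpha$ shows that $\theta_x$ is a transported density. Since $J>0$, so are $|\theta_x|$ and the positive and negative parts $(\theta_x)_\pm$. In particular,
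\begin{equation}\label{eq:mass}
\av{|\theta_x|}=m,\qquad \av{(\theta_x)_+}=\av{(\theta_x)_-}=\frac m2
\end{equation}
at all times. These facts use only the two transport equations in \eqref{eq:HL}.

\begin{lemma}[Local theory]\label{lem:local}
Smooth data generate a unique maximal smooth solution. If $T_+<\infty$, then $\int_0^{T_+}\|u_x\|_\infty\dd t=\infty$. Moreover, for every $W>0$ with $W\ge\|\omega\|_\infty$,
\begin{equation}\label{eq:log}
\|u_{xx}\|_2\le\|\omega_x\|_2,\qquad
\|u_x\|_\infty\le CW\log\Bigl(e+\frac{\|\omega_x\|_2}W\Bigr),
\end{equation}
where $C$ is an absolute constant.
\end{lemma}

The proof is in Appendix~\ref{app:local}. To pass from $u_x$ to $\omega$, we use the fact that $\theta_x$ keeps its sign along each trajectory.

\begin{proposition}[Vorticity criterion]\label{prop:BKM}
If $T_+<\infty$, then $\int_0^{T_+}\|\omega\|_\infty\dd t=\infty$, and $\|\omega(t)\|_\infty\to\infty$ as $t\uparrow T_+$.
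\end{proposition}

\begin{proof}
Regard the label $\alpha$ and the Jacobian $J$ as functions of $(x,t)$, so that $\alpha_x=1/J$ and $D\log J=u_x$. Put
\[
\Omega=\omega-\omega_0(\alpha),\qquad
W(t)=1+\|\omega_0\|_\infty+\|\Omega(t)\|_\infty,\qquad
A(t)=\int_0^t\|u_x\|_\infty\dd s .
\]
The function $\Omega$ vanishes initially, and $D\Omega=\theta_x=\theta_0'(\alpha)/J$ has a fixed sign along each trajectory. Hence $W$ is nondecreasing and locally Lipschitz on $[0,T_+)$. It also satisfies
\begin{equation}\label{eq:W}
\|\omega\|_\infty\le W\le 1+2\|\omega_0\|_\infty+\|\omega\|_\infty .
\end{equation}

Introduce $q=\partial_x\log J$ and $r=\omega_x+\Omega q$. We have
\[
D\omega_x=-u_x\omega_x+\theta_{xx},\qquad
\theta_{xx}=\frac{\theta_0''(\alpha)}{J^2}-\theta_xq .
\]
The term $\theta_xq$ cancels in the equation for $r$, and we obtain
\[
Dq=-u_xq+u_{xx},\qquad Dr=-u_xr+\Omega u_{xx}+\frac{\theta_0''(\alpha)}{J^2}.
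\]
Since $J^{-1}\le e^A$, the $L^2$ energy estimates for these equations read, for almost every $t$,
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\|q\|_2&\le\tfrac12\|u_x\|_\infty\|q\|_2+\|u_{xx}\|_2,\\
\frac{\mathrm d}{\mathrm dt}\|r\|_2&\le\tfrac12\|u_x\|_\infty\|r\|_2+W\|u_{xx}\|_2+\|\theta_0''\|_\infty e^{2A}.
\end{align*}
Set $Y=\|q\|_2+W^{-1}(\|r\|_2+e^{2A})$. Then $\|u_{xx}\|_2\le\|\omega_x\|_2\le WY$, and \eqref{eq:log} gives $\|u_x\|_\infty\le CW\log(e+Y)$. Because $W^{-1}$ is nonincreasing,
\[
Y'\le\bigl(2\|u_x\|_\infty+2W+\|\theta_0''\|_\infty\bigr)Y\le C'\,W\,Y\log(e+Y),
\]
where $C'$ depends only on $\theta_0$.

If $W$ were integrable on $[0,T_+)$, Gronwall's inequality would bound $\log(e+Y)$. Then $\|u_x\|_\infty$ would be integrable, contrary to Lemma~\ref{lem:local}. Thus $W$ is not integrable, and by monotonicity it tends to infinity. Both assertions follow from \eqref{eq:W}.
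\end{proof}

\section{The positive force and its entropy bound}\label{sec:force}

We now study the quadratic term in the material equation for $H\omega$. We first write it as a sum of squares, which compares every layer law with the HL law. We then express the HL force through the harmonic extension of the vorticity. This second formula yields the entropy inequality on which the rest of the paper depends.

Applying $H$ to the vorticity equation gives
\begin{equation}\label{eq:strain}
D(H\omega)=H\theta_x-[H,u]\omega_x,\qquad [H,u]\omega_x=H(u\omega_x)-uH\omega_x .
\end{equation}
We write $\frF(\omega)$ for the commutator $[H,u]\omega_x$ in the HL case $u_x=H\omega$. It is the periodic version of the force in \cite{HQS}.

\subsection{The square representation}

\begin{lemma}[Sum of squares]\label{lem:squares}
Let $\omega$ be smooth and real, and let $(b_k)_{k\ge1}$ be a bounded real sequence. Define $v$ by $\hat v(0)=0$ and $\hat v(k)=-b_{|k|}\hat\omega(k)$. With $\zeta_k=\hat\omega(k)e^{\mathrm ikx}$ and $d_n=b_n/n$,
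\begin{equation}\label{eq:squares}
[H,v]\omega_x=2\sum_{j,k\ge1}jk\,d_{\max(j,k)}\,\zeta_j\overline{\zeta_k}
=2\sum_{n\ge1}(d_n-d_{n+1})\Bigl|\sum_{k=1}^nk\zeta_k\Bigr|^2 .
\end{equation}
In particular, $[H,v]\omega_x\ge0$ whenever $(d_n)$ is nonincreasing.
\end{lemma}

\begin{proof}
For nonzero integers $j,k$, the coefficient of $\hat v(j)\hat\omega(k)e^{\mathrm i(j+k)x}$ in the commutator is $k(\sgn(j+k)-\sgn k)$. It equals $-2|k|$ if $jk<0$ and $|j|>|k|$. It equals $-|k|$ if $j=-k$, and it vanishes otherwise. Since $\zeta_{-k}=\overline{\zeta_k}$,
\[
[H,v]\omega_x=2\sum_{j>k\ge1}k\,b_j\bigl(\zeta_j\overline{\zeta_k}+\overline{\zeta_j}\zeta_k\bigr)+2\sum_{k\ge1}k\,b_k|\zeta_k|^2 .
\]
This is the first expression in \eqref{eq:squares}. The second follows from
\[
d_{\max(j,k)}=\sum_{n\ge\max(j,k)}(d_n-d_{n+1}).
\]
All sums converge absolutely or telescope, because $\hat\omega$ decays rapidly and $d_n\to0$.
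\end{proof}

The HL law corresponds to $d_n=n^{-2}$. Therefore
\begin{equation}\label{eq:F}
\frF(\omega)=2\sum_{j,k\ge1}\frac{\min(j,k)}{\max(j,k)}\,\zeta_j\overline{\zeta_k}\ \ge0 .
\end{equation}

\begin{lemma}[Comparison of layer laws]\label{lem:compare}
For every layer law, the pointwise inequality
\[
[H,u]\omega_x\ge\frac{s_1}2\,\frF(\omega)
\]
holds on $\T$.
\end{lemma}

\begin{proof}
Put $c=s_1/2$ and $\sigma_k=ks_k=\int_0^\infty e^{-z}\phi(z/k)\dd z$. The sequence $(s_k)$ is nonincreasing. The sequence $(\sigma_k)$ is nondecreasing, because $\phi$ is nonincreasing. Hence $\sigma_k\ge2c$, and
\[
\sigma_{k+1}-\sigma_k\le s_k=\frac{\sigma_k}k\le\frac2k(\sigma_k-c).
\]
It follows that $\sigma_{k+1}-c\le(1+1/k)^2(\sigma_k-c)$. Thus $d_k=(\sigma_k-c)/k^2$ is nonincreasing. Apply Lemma~\ref{lem:squares} with $b_k=s_k-c/k$. The corresponding commutator is $[H,u]\omega_x-c\,\frF(\omega)$.
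\end{proof}

\subsection{The Littlewood--Paley identity and entropy}

Let $\tilde g(x,y)=\sum_k\hat g(k)e^{\mathrm ikx-|k|y}$ denote the bounded harmonic extension of $g$ to $\T\times(0,\infty)$. For a function of $(x,y)$, the bracket $\av{\cdot}$ denotes the mean in $x$.

\begin{lemma}[The force as a square function]\label{lem:LP}
For smooth real $\omega$ and $\varrho$,
\begin{equation}\label{eq:LP}
\av{\varrho\,\frF(\omega)}=2\int_0^\infty y\,\av{\tilde\varrho\,|\nabla\tilde\omega|^2}\dd y .
\end{equation}
\end{lemma}

\begin{proof}
We have $|\nabla\tilde\omega|^2=4\bigl|\sum_{k\ge1}k\zeta_ke^{-ky}\bigr|^2$. Since $j+k+|j-k|=2\max(j,k)$,
\[
\av{\tilde\varrho\,|\nabla\tilde\omega|^2}
=4\sum_{j,k\ge1}jk\,\hat\omega(j)\overline{\hat\omega(k)}\,\hat\varrho(k-j)\,e^{-2\max(j,k)y}.
\]
Integration against $y\dd y$ replaces the exponential by $1/(4\max(j,k)^2)$. The right side of \eqref{eq:LP} is therefore
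\[
2\sum_{j,k\ge1}\frac{\min(j,k)}{\max(j,k)}\,\hat\omega(j)\overline{\hat\omega(k)}\,\hat\varrho(k-j),
\]
which equals the left side by \eqref{eq:F}.
\end{proof}

For a continuous function $\varrho\ge0$ that is not identically zero, define
\[
\Ent(\varrho)=\Bigl\langle\varrho\log\frac{\varrho}{\av\varrho}\Bigr\rangle\ge0 .
\]
The force at a single point does not control $\omega$ or $H\omega$ there, because arbitrarily many scales may contribute. After averaging against $\varrho$, the loss is only the entropy of $\varrho$.

\begin{proposition}[Entropy inequality]\label{prop:entropy}
For smooth real $\omega$ and continuous $\varrho\ge0$ with $\varrho\not\equiv0$,
\begin{equation}\label{eq:entropy}
\av{\varrho\,H\omega}^2+\av{\varrho\,(\omega-\av\omega)}^2\le2\,\Ent(\varrho)\,\av{\varrho\,\frF(\omega)} .
\end{equation}
\end{proposition}

\begin{proof}
The functions $\tilde\varrho(\cdot,\varepsilon)$ are smooth and strictly positive, and they converge uniformly to $\varrho$ as $\varepsilon\downarrow0$. Both sides of \eqref{eq:entropy} pass to this limit. We may therefore assume that $\varrho$ is smooth and strictly positive.

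Suppose that $G$ is smooth on $\T\times[0,\infty)$ and that $G-G_\infty$ decays exponentially with its derivatives, for some constant $G_\infty$. Two integrations by parts give
\begin{equation}\label{eq:Green}
\av{G(\cdot,0)}-G_\infty=\int_0^\infty y\,\av{\Delta G}\dd y .
\end{equation}
The choice $G=\tilde\varrho\log\tilde\varrho$ yields
\begin{equation}\label{eq:Fisher}
\Ent(\varrho)=\int_0^\infty y\,\Bigl\langle\frac{|\nabla\tilde\varrho|^2}{\tilde\varrho}\Bigr\rangle\dd y .
\end{equation}

Now fix real numbers with $\beta_1^2+\beta_2^2=1$, and put $g=\beta_1H\omega+\beta_2(\omega-\av\omega)$. By the Cauchy--Riemann equations, the gradients of $\widetilde{H\omega}$ and $\tilde\omega$ are orthogonal and have equal length. Hence $|\nabla\tilde g|=|\nabla\tilde\omega|$. Since $\av g=0$, formula \eqref{eq:Green} with $G=\tilde\varrho\,\tilde g$ gives
\[
\av{\varrho\,g}=2\int_0^\infty y\,\av{\nabla\tilde\varrho\cdot\nabla\tilde g}\dd y .
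\]
Cauchy--Schwarz, followed by \eqref{eq:Fisher} and \eqref{eq:LP}, yields
\[
\av{\varrho\,g}^2\le4\int_0^\infty y\,\Bigl\langle\frac{|\nabla\tilde\varrho|^2}{\tilde\varrho}\Bigr\rangle\dd y
\int_0^\infty y\,\av{\tilde\varrho\,|\nabla\tilde\omega|^2}\dd y
=2\,\Ent(\varrho)\,\av{\varrho\,\frF(\omega)}.
\]
Maximizing over $(\beta_1,\beta_2)$ proves \eqref{eq:entropy}.
\end{proof}

\section{Universal blowup and gradient growth}\label{sec:blowup}

The blowup argument has two steps. We first find a functional whose derivative dominates both the averaged force and $\|\theta_x\|_2^2$. The entropy inequality then bounds this functional by the square root of its own derivative, up to a logarithm. The case of constant $\theta$ is treated at the end by a convexity argument for the entropy itself.

\subsection{A monotone functional}

In this subsection and the next, $\omega,\theta,u$ are any smooth functions on $\T\times(t_-,t_+)$ that satisfy the two transport equations in \eqref{eq:HL}. We assume that $t_-<0<t_+$ and $m>0$. In place of a velocity law, we require only that
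\begin{equation}\label{eq:coercive}
\av{|\theta_x|\,[H,u]\omega_x}\ge c\,\av{|\theta_x|\,\frF(\omega)}\qquad(t_-<t<t_+)
\end{equation}
for some constant $c>0$. Define
\begin{equation}\label{eq:Z}
Z=2\av{\omega\,\theta_x}-\av{|\theta_x|\,H\omega},\qquad
E=\|\theta_x\|_2^2,\qquad V=\av{|\theta_x|\,\frF(\omega)} .
\end{equation}
Note that $V\ge0$ by \eqref{eq:F}, and that $E\ge m^2$ by \eqref{eq:mass}. For the HL law, the second term of $Z$ is the compression rate $-u_x$ averaged against $|\theta_x|$. The first term is added to absorb the contribution of $H\theta_x$ in \eqref{eq:strain}.

\begin{lemma}[Monotonicity and closure]\label{lem:Z}
The function $Z$ is smooth in time, and
\begin{equation}\label{eq:closure}
Z'\ge E+cV,\qquad Z^2\le10\,m\,V\log\frac{2E}{m^2}.
\end{equation}
\end{lemma}

\begin{proof}
Both $\theta_x$ and $|\theta_x|$ are transported densities, so $Z$ is smooth in time. Identities \eqref{eq:transport} and \eqref{eq:strain}, together with $D\omega=\theta_x$, give
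\[
Z'=2\av{\theta_x^2}-\av{|\theta_x|\,H\theta_x}+\av{|\theta_x|\,[H,u]\omega_x}.
\]
The middle term has modulus at most $\|\theta_x\|_2\|H\theta_x\|_2\le E$. The first inequality now follows from \eqref{eq:coercive}.

For the second, put $\varrho_\pm=(\theta_x)_\pm$ and $V_\pm=\av{\varrho_\pm\frF(\omega)}$, so that $V_++V_-=V$. Since $\av{\theta_x}=0$, we may subtract the mean of $\omega$ and write
\[
Z=\sum_\pm\Bigl(\pm2\av{\varrho_\pm(\omega-\av\omega)}-\av{\varrho_\pm H\omega}\Bigr).
\]
By Proposition~\ref{prop:entropy}, each summand has modulus at most $\sqrt5\,\bigl(2\Ent(\varrho_\pm)V_\pm\bigr)^{1/2}$. Hence
\[
Z^2\le10\,V\bigl(\Ent(\varrho_+)+\Ent(\varrho_-)\bigr).
\]
The functions $\varrho_\pm$ are never simultaneously positive, and each has mean $m/2$. Jensen's inequality for the probability density $|\theta_x|/m$ therefore gives
\[
\Ent(\varrho_+)+\Ent(\varrho_-)=\Bigl\langle|\theta_x|\log\frac{2|\theta_x|}m\Bigr\rangle\le m\log\frac{2E}{m^2}. \qedhere
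\]
\end{proof}

\subsection{The Riccati inequality}

The logarithm in \eqref{eq:closure} contains $E$, which is itself bounded by $Z'$. The two inequalities therefore form a closed system.

\begin{proposition}[Lifespan bound]\label{prop:life}
Under \eqref{eq:coercive}, we have $t_+-t_-\le17(cm)^{-1/2}$. Moreover, with $d(t)=\sqrt{cm}\,(t_+-t)$,
\begin{equation}\label{eq:rate}
\int_0^tE\dd s\le|Z(0)|+\sqrt{\frac{m^3}c}\;\frac{30}{d(t)}\Bigl(1+2\log\frac{60}{d(t)}\Bigr)\qquad(0\le t<t_+).
\end{equation}
\end{proposition}

\begin{proof}
Introduce the normalized quantities
\[
\tau=\sqrt{cm}\;t,\qquad z=\sqrt{\frac c{m^3}}\;Z,\qquad P=\frac{\mathrm dz}{\mathrm d\tau}=\frac{Z'}{m^2}.
\]
The first inequality in \eqref{eq:closure} and the bound $E\ge m^2$ give
\[
P\ge1,\qquad E\le m^2P,\qquad cV\le m^2(P-1).
\]
The second inequality in \eqref{eq:closure} then becomes
\[
|z|\le\Psi(P),\qquad \Psi(P)=\sqrt{10(P-1)\log(2P)} .
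\]
The function $\Psi$ is an increasing bijection from $[1,\infty)$ onto $[0,\infty)$. Thus $z$ is strictly increasing and satisfies
\begin{equation}\label{eq:Riccati}
\frac{\mathrm dz}{\mathrm d\tau}\ge\Psi^{-1}(|z|).
\end{equation}
Separating variables, and then using Fubini's theorem, we find
\[
\sqrt{cm}\,(t_+-t_-)\le2\int_0^\infty\frac{\mathrm dz}{\Psi^{-1}(z)}
=2\int_0^\infty\!\!\int_{\Psi^{-1}(z)}^\infty\frac{\mathrm dP}{P^2}\dd z
=2\int_1^\infty\frac{\Psi(P)}{P^2}\dd P .
\]
By Cauchy--Schwarz, the square of the last expression is at most
\[
40\int_1^\infty\frac{P-1}{P^{5/2}}\dd P\int_1^\infty\frac{\log(2P)}{P^{3/2}}\dd P
=40\cdot\frac43\,(4+2\log2)<288<17^2 .
\]
This proves the lifespan bound.

For \eqref{eq:rate}, we first observe that
\[
\Psi^{-1}(z)\ge\frac{z^2}{30\log z}\qquad(z\ge2).
\]
Indeed, this is immediate if $\Psi^{-1}(z)>z^2$. Otherwise $\log(2\Psi^{-1}(z))\le3\log z$, and the claim follows from the definition of $\Psi$.

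At a time when $z\ge2$, integration of \eqref{eq:Riccati} up to $t_+$ now gives
\[
d\le\frac{30(1+\log z)}z\le\frac{60}{\sqrt z}.
\]
The outer inequality gives $\log z\le2\log(60/d)$, and the first one then yields
\[
z\le\frac{30}d\Bigl(1+2\log\frac{60}d\Bigr).
\]
The right side exceeds $2$ because $d\le17$, so this bound also holds when $z<2$. Finally, $\int_0^tE\dd s\le Z(t)-Z(0)$ by \eqref{eq:closure}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:layer}]
Since $\theta_0$ is nonconstant, $m>0$. For the HL law, \eqref{eq:coercive} holds with equality for $c=1$. For a general layer law, it holds with $c=s_1/2$ by Lemma~\ref{lem:compare}. Proposition~\ref{prop:life}, applied on $(T_-,T_+)$, gives assertions (i) and (iii). Proposition~\ref{prop:BKM} and time reversal give (ii).
\end{proof}

The wall traces of a smooth $x$-periodic solution of \eqref{eq:Bous} also satisfy the two transport equations. Proposition~\ref{prop:life} thus shows that, if $\theta$ is nonconstant on the wall, such a solution cannot remain smooth and satisfy \eqref{eq:coercive} for longer than $17(cm)^{-1/2}$. We do not know how to propagate \eqref{eq:coercive} for the two-dimensional equations.

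\subsection{The regime of constant $\theta$}

When $\theta$ is constant, the square root of an entropy obeys the same differential inequality as the inverse Jacobian power in \cite{HQS}.

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
The vorticity is transported, so $\|\omega\|_\infty$ is constant. Proposition~\ref{prop:BKM} shows that the solution is global. The mean $\bar\omega=\av\omega$ is conserved, because its derivative is $\av{\omega H\omega}=0$. The function
\[
\varrho=(\omega-\bar\omega)_+\,|\omega_x|
\]
is a transported density. By \eqref{eq:transport}, the quantities $\av\varrho$ and $b=\av{\varrho\,(\omega-\bar\omega)}$ are conserved. Both are positive, since $\omega_0$ is nonconstant.

Let $S(t)=\Ent(\varrho(\cdot,t))$ and $\varrho_0=\varrho(\cdot,0)$. In Lagrangian variables,
\[
S(t)=S(0)-\av{\varrho_0\log J(t,\cdot)} .
\]
Thus $S$ is smooth, and \eqref{eq:transport} and \eqref{eq:strain} give
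\[
S'=-\av{\varrho\,H\omega},\qquad S''=\av{\varrho\,\frF(\omega)} .
\]
Proposition~\ref{prop:entropy} now reads $(S')^2+b^2\le2SS''$. In particular $S>0$, and $R=\sqrt S$ satisfies
\[
R''=\frac{2SS''-(S')^2}{4R^3}\ge\frac{b^2}{4R^3}.
\]
If $R'\le0$ on $[0,\infty)$, then $R\le R(0)$ there. This would give $R''\ge b^2/(4R(0)^3)$, which is incompatible with $R'\le0$. Hence $R'$ is positive at some time, and convexity gives $S(t)\ge c_1t^2$ for large $t$ and some $c_1>0$.

Finally, Jensen's inequality gives
\[
S\le\av\varrho\log\frac{\|\varrho\|_2^2}{\av\varrho^2},\qquad
\|\varrho\|_2\le2\|\omega_0\|_\infty\|\omega_x\|_2 .
\]
This proves the lower bound as $t\to+\infty$. Time reversal gives it as $t\to-\infty$.
\end{proof}

\appendix
\section{Sobolev estimates and local existence}\label{app:local}

This appendix proves Lemma~\ref{lem:local}. The arguments are standard, and for the HL law the local theory also appears in \cite{CHKLSY}. We check that they apply to every layer law.

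Write $\phi(y)=\nu((y,\infty])$ for almost every $y$, where $\nu$ is a positive measure on $(0,\infty]$ of mass at most one. Then $ks_k=\int(1-e^{-ka})\dd\nu(a)$. With the convention $\tilde\omega(\cdot,\infty)=\av\omega$, this means that
\[
u_x=Hg,\qquad g=\int\bigl(\omega-\tilde\omega(\cdot,a)\bigr)\dd\nu(a).
\]
In particular, $\|g\|_\infty\le2\|\omega\|_\infty$. The multiplier $ks_k$ lies in $[0,1]$, so $\|\partial_x^\ell u_x\|_2\le\|\partial_x^\ell g\|_2\le\|\partial_x^\ell\omega\|_2$ for every $\ell\ge0$. This contains the first bound in \eqref{eq:log}.

For the second bound, split the integral
\[
Hg(x)=\frac1{2\pi}\int_{-\pi}^\pi\bigl(g(x-z)-g(x)\bigr)\cot\frac z2\dd z
\]
at $|z|=\varepsilon<1$. The inner part is at most $C\sqrt\varepsilon\,\|\omega_x\|_2$, and the outer part is at most $CW\log(\pi/\varepsilon)$. It remains to choose $\varepsilon=(e+\|\omega_x\|_2/W)^{-2}$.

The pair $(\omega,\theta_x)$ solves
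\begin{equation}\label{eq:system}
D\omega=\theta_x,\qquad D\theta_x=-u_x\theta_x .
\end{equation}
Differentiate these equations $\ell\ge1$ times. Apart from the transport terms and the linear source $\partial_x^\ell\theta_x$, every term has the form $\partial_x^iu_x\,\partial_x^{\ell-i}f$, with $f\in\{\omega,\theta_x\}$ and $0\le i\le\ell$. The Gagliardo--Nirenberg inequality bounds its $L^2$ norm by
\[
C_\ell\bigl(\|u_x\|_\infty\|f\|_{H^\ell}+\|f\|_\infty\|u_x\|_{H^\ell}\bigr).
\]
Therefore $X_\ell=\|\omega\|_{H^\ell}+\|\theta_x\|_{H^\ell}$ satisfies
\begin{equation}\label{eq:energy}
X_\ell'\le C_\ell\bigl(1+\|u_x\|_\infty+\|\omega\|_\infty+\|\theta_x\|_\infty\bigr)X_\ell\le C_\ell'(1+X_1)X_\ell .
\end{equation}
The same estimate holds for the Friedrichs regularization of \eqref{eq:system}. As in \cite[Chapter~3]{MB}, it produces a smooth solution on a time interval that depends only on $X_1(0)$. Uniqueness follows from the $L^2$ estimate for the difference of two solutions of \eqref{eq:system}, because the velocity difference is bounded in $H^1$ by the $L^2$ norm of the vorticity difference.

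Suppose finally that $T_+<\infty$ and $\int_0^{T_+}\|u_x\|_\infty\dd t<\infty$. Integrating \eqref{eq:system} along trajectories bounds first $\|\theta_x\|_\infty$ and then $\|\omega\|_\infty$. By \eqref{eq:energy}, every $X_\ell$ remains bounded on $[0,T_+)$. The solution then extends beyond $T_+$, which is a contradiction. This completes the proof of Lemma~\ref{lem:local}.

\end{document}
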